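\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\fS}{\mathfrak S}
\newcommand{\e}{\mathbf e}
\newcommand{\vy}{\mathbf y}

\begin{document}

\title[Prime values of ternary quadratic forms]
{Prime Values of Ternary Quadratic Forms on Product Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an asymptotic formula for the prime values of any nonsingular
primitive ternary quadratic form on a product of three arbitrary subsets
of $\{1,\ldots,N\}$ of density at least a negative power of $\log N$.
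For prime variables it yields the asymptotic formula of Bateman--Horn type.
In particular, $p_1p_2+p_1p_3+p_2p_3$ is prime for infinitely many triples of
primes. These numbers have size about $N^2$, and the works of Fouvry and
Shparlinski, Baker and Irving had produced prime factors of size
$N^{1.188}$. We also deduce a conjecture of Ufnarovski and {\AA}hlander on the
arithmetic derivative.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

Let $Q(x,y,z)$ be a quadratic form with integer coefficients and nonzero
determinant. For sets $\cX,\cY,\cZ\subseteq\{1,\ldots,N\}$ of cardinalities
$X,Y,Z$ we consider the sum
$$
P_Q(\cX,\cY,\cZ)=\sum_{x\in\cX}\sum_{y\in\cY}\sum_{z\in\cZ}\Lambda(|Q(x,y,z)|),
$$
where $\Lambda$ is the von Mangoldt function and $\Lambda(0)=0$. If the sets
are fairly dense, one expects this sum to be governed only by the
divisibility of the values of $Q$ by small primes.

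The case in which all three sets consist of the primes up to $N$ has been
studied for the form
\begin{equation}\label{eq:Q0}
Q_0(x,y,z)=xy+xz+yz
\end{equation}
in~\cite{Bak,FoSh,Irv}. To our knowledge it has remained open whether
$Q_0(p_1,p_2,p_3)$ is prime infinitely often.

We confirm the expectation above for every $Q$, assuming nothing about the
sets except their size. We deduce this from the following principle: a bounded
function $F$ with small Fourier coefficients cannot correlate, along the values
of $Q$, with a product of arbitrary weights in $x$, $y$ and $z$.

A direct use of the Cauchy inequality leads to the equation
$Q(x,y,z)=Q(x',y',z')$. It typically has very few solutions $(x,x')$ once the
other variables are fixed, which leaves no room for cancellation. We create
this room by imposing congruence conditions before applying the Cauchy
inequality. If $Q$ contains the term $x^2$, the modulus has many prime factors.
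If $Q$ has no square terms, the modulus is a prime divisor of
$\partial Q/\partial x$.

Imposing congruences in this way is an old device, familiar from the
$q$-analogue of the van der Corput method~\cite{HB}. Moduli with many prime
factors also appear in the recent work~\cite{Four} on sums of four squares of
primes. To pass to arbitrary weights we replace one of them by a dual function,
as is common in additive combinatorics, see for example~\cite{PePr}.

\subsection{General notation}

The form $Q$ is fixed and $N$ is a large integer. We put
$$
\cL=\log N,\qquad M=\|Q\|N^2,
$$
where $\|Q\|$ is the sum of the absolute values of the coefficients of $Q$.
The form is \emph{primitive} if these coefficients are coprime. Unless stated
otherwise, $x,y,z$ and $x',y',z'$ run over $\{1,\ldots,N\}$, and $p$ runs over
primes. We write
\begin{equation}\label{eq:ast}
Q(x,y,z)=ax^2+s(y,z)x+t(y,z).
\end{equation}

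Constants in the symbols $O$ and $\ll$ may depend on $Q$ and on the parameters
$A$ and $B$. The notation $U\lesssim V$ stands for $U\ll V\cL^{C}$ with an
absolute constant $C$. For $m\ne0$ we denote by $\tau(m)$ the number of positive
divisors of $m$, and by $\omega(m)$ the number of its prime divisors. For a
finitely supported function $f$ on $\Z$ we set
$$
\widehat f(\theta)=\sum_n f(n)\e(\theta n),\qquad
c_f(h)=\sum_n f(n+h)\overline{f(n)},
$$
where $\e(\theta)=\exp(2\pi i\theta)$.

\subsection{Previous results}

Fouvry and Shparlinski~\cite{FoSh} used Kloosterman sums over primes to show that
$Q_0(p_1,p_2,p_3)$, with primes $p_i\in[N,2N)$, can have a prime factor larger than
$N^{\vartheta}$ with $\vartheta=1.1002$. Baker~\cite{Bak} reached
$\vartheta=1.167$ and Irving~\cite{Irv} reached $\vartheta=1.188$. A prime value
corresponds to $\vartheta=2$.

If one variable splits off, that is, if $s=0$ in~\eqref{eq:ast}, then
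$P_Q(\cX,\cY,\cZ)$ can be treated by the circle method, as in the work of
Hua~\cite{Hua} on squares of primes. For general $Q$ the mean square approach
leads to a quadratic equation in six variables. Prime solutions of generic
quadratic equations have been counted in eight variables by Green~\cite{Gre},
and recently in seven variables in~\cite{Seven}.

Green and Sawhney~\cite{GrSa} have counted the prime values of the binary forms
$x^2+ny^2$ at prime arguments. Results on binary forms do not help
with~\eqref{eq:Q0}, which becomes reducible when two variables are set equal.

For arbitrary dense sets, the prime factors of $x+y$ and of $xy+1$ have been
studied by S\'ark\"ozy and Stewart, see~\cite{SaSt} and the references therein.

\section{New results}

\subsection{Bounds for weighted sums}

We call $F:\Z\to\mathbb C$ an \emph{$H$-uniform} function if it is supported on
$[-M,M]$ and
$$
\max_n|F(n)|\le1,\qquad \max_\theta|\widehat F(\theta)|\le N^2/H.
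$$
For complex weights $\gamma=(\gamma_{y,z})$ with $|\gamma_{y,z}|\le1$ we put
$$
S(F;\gamma)=\sum_x\Bigl|\sum_{y,z}\gamma_{y,z}F(Q(x,y,z))\Bigr|.
$$
The trivial bound is $N^3$. After a permutation of the variables, each
nonsingular form falls under one of the next two results.

\begin{theorem}\label{thm:sq}
Suppose that $a\ne0$ in~\eqref{eq:ast}. There is an absolute constant $c>0$ such
that for $16\le H\le N$ and every $H$-uniform function $F$,
$$
S(F;\gamma)\lesssim N^3H^{-c/\log\log H}.
$$
\end{theorem}

\begin{theorem}\label{thm:nosq}
Suppose that $Q$ contains none of the monomials $x^2,y^2,z^2$. Let
$16\le H\le N$, and let $\gamma$ be supported on pairs for which $s(y,z)$ is
nonzero and has a prime factor in $(H,N^{1/2}]$. Then for every $H$-uniform
function $F$,
$$
S(F;\gamma)\lesssim N^3H^{-1/24}.
$$
\end{theorem}

\subsection{Prime values on arbitrary sets}

Let
$$
w=\exp\bigl((\log M)^{1/10}\bigr),\qquad W=\prod_{p<w}p,
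$$
and let $R_Q(\cX,\cY,\cZ)$ be the number of $(x,y,z)\in\cX\times\cY\times\cZ$ with
$\gcd(Q(x,y,z),W)=1$.

\begin{theorem}\label{thm:sets}
Let $Q$ be nonsingular and primitive, and let $A>0$. For arbitrary sets
$\cX,\cY,\cZ\subseteq\{1,\ldots,N\}$,
$$
P_Q(\cX,\cY,\cZ)=\frac{W}{\varphi(W)}R_Q(\cX,\cY,\cZ)
+O\bigl(XYZ\cL^{-4/5}+N^3\cL^{-A}\bigr).
$$
The term $XYZ\cL^{-4/5}$ can be omitted if $Q$ contains one of $x^2,y^2,z^2$.
\end{theorem}

Here $W/\varphi(W)$ has order $\cL^{1/10}$, and for typical sets the main term
has order $XYZ$. The theorem contains a local-to-global principle. If
$XYZ\ge N^3\cL^{-A}$ and a proportion at least $\cL^{-4/5}$ of the triples give
a value free of primes below $w$, then $|Q|$ takes prime values on
$\cX\times\cY\times\cZ$. (Proper prime powers are negligible by
Lemma~\ref{lem:energy} below.)

\subsection{Applications}

Let $\rho(d)$ be the number of zeros of $Q$ modulo $d$ with all three
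coordinates coprime to $d$, and put
$$
\fS(Q)=\prod_p\left(1-\frac1p\right)^{-1}\left(1-\frac{\rho(p)}{(p-1)^3}\right).
$$
The factors are $1+O(p^{-2})$, so $\fS(Q)>0$ unless $\rho(p)=(p-1)^3$ for
some $p$.

\begin{theorem}\label{thm:primes}
Let $Q$ be nonsingular and primitive. The number of triples of primes
$p_1,p_2,p_3\le N$ for which $|Q(p_1,p_2,p_3)|$ is prime equals
$$
\bigl(\fS(Q)+O(\cL^{-4/5})\bigr)\frac{N^3}{2(\log N)^4}.
$$
\end{theorem}

For the form~\eqref{eq:Q0} we have $\rho(p)=(p-1)(p-2)$, which gives:

\begin{cor}\label{cor:Q0}
The number of triples of primes $p_1,p_2,p_3\le N$ for which
$p_1p_2+p_1p_3+p_2p_3$ is prime is asymptotic to
$$
\prod_p\left(1+\frac1{(p-1)^3}\right)\frac{N^3}{2(\log N)^4}.
$$
\end{cor}

The arithmetic derivative is defined by $p'=1$ and $(mn)'=m'n+mn'$. Ufnarovski
and {\AA}hlander~\cite{UfAh} conjectured that the equation $n''=1$ has infinitely
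many solutions. This would follow from the twin prime conjecture, because
$(2p)'=p+2$. Since $(p_1p_2p_3)'=Q_0(p_1,p_2,p_3)$, Corollary~\ref{cor:Q0}
proves it unconditionally.

\begin{cor}
There are infinitely many positive integers $n$ with $n''=1$.
\end{cor}

\section{Preliminaries}

We use the bounds $\sum_{m\le K}\tau(m)^j\ll K(\log K)^{2^j-1}$, $j=1,2,3$, and
$\sum_{m\le K}\gcd(m,n)\le K\tau(n)$ without further comment.

\subsection{Quadratic equations and correlations}

\begin{lemma}\label{lem:energy}
Let $f$ be a fixed nonsingular integral quadratic form in $n\ge2$ variables. The
equation $f(\mathbf u)=f(\mathbf u')$ has $O(N^{2n-2}\cL^3)$ solutions in integer
vectors of size $O(N)$. Consequently, for any finite set $\cE\subseteq\Z$,
$$
\#\{(x,y,z):Q(x,y,z)\in\cE\}\ll(\#\cE)^{1/2}N^2\cL^{3/2}.
$$
\end{lemma}

\begin{proof}
A nonzero multiple of $f$ equals $\sum c_iL_i^2$, with nonzero integers $c_i$ and
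independent integral linear forms $L_i$. Let
$G(\theta)=\sum_{|u|\le CN}\e(\theta u^2)$ with a large constant $C$. By the
H\"older inequality the number of solutions is at most
$$
\int_0^1|G|^{2n}\ll N^{2n-4}\int_0^1|G|^4
\ll N^{2n-4}\Bigl(N^2+\sum_{1\le m\le C^2N^2}\tau(m)^2\Bigr).
$$
The second claim follows from the first by the Cauchy inequality.
\end{proof}

\begin{lemma}\label{lem:corr}
Let $2\le K\le N^2$. Suppose that $f$ is supported on an interval of length $O(K)$,
that $|f|\le1$ and that $|\widehat f|\le\delta K$. Then
$$
\int_0^1|\widehat f|^4\ll\delta^2K^3,\qquad
\sum_{h\ne0}\tau(h)|c_f(h)|\lesssim\delta K^2,
$$
and for every integer $r\ge1$,
$$
\sum_{b\bmod r}\ \sum_h\Bigl|\sum_{n\equiv b\bmod r}f(n+h)\overline{f(n)}\Bigr|
\ll r^{1/2}\delta K^2.
$$
\end{lemma}

\begin{proof}
By the Parseval identity,
$\sum_h|c_f(h)|^2=\int_0^1|\widehat f|^4\ll\delta^2K^3$. In the same way, if $f_b$
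is the restriction of $f$ to the class $b$ modulo $r$, then
$$
\sum_{b\bmod r}\ \sum_h\Bigl|\sum_nf(n+h)\overline{f_b(n)}\Bigr|^2
=\sum_{b\bmod r}\int_0^1|\widehat f|^2|\widehat{f_b}|^2\ll\delta^2K^3.
$$
Only $h=O(K)$ contribute, and it remains to use the Cauchy inequality.
\end{proof}

\subsection{Sums with a linear phase}

If $a\ne0$, we complete the square:
\begin{equation}\label{eq:square}
4aQ=\xi^2-\Delta(y,z),\qquad \xi=2ax+s(y,z),\qquad\Delta=s^2-4at.
\end{equation}
The binary form $\Delta$ is nonsingular because $Q$ is.

If $Q$ has no square terms, then $s=b_1y+b_2z$ and $t=b_3yz$, where
$b_1b_2b_3\ne0$ by nonsingularity. We then put $v=b_1y-b_2z$. The pair $(s,v)$
determines $(y,z)$, and
\begin{equation}\label{eq:sv}
4b_1b_2t=b_3(s^2-v^2).
\end{equation}

In the next two lemmas $F$ is $H$-uniform and $16\le H\le N$.

\begin{lemma}\label{lem:split}
Let $a\ne0$. Put $F_1(m)=F(m/4a)$ if $4a\mid m$, and $F_1(m)=0$ otherwise. For
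any coefficients $|\beta_\xi|\le1$ supported on integers $\xi=O(N)$,
$$
\sum_{y,z}\Bigl|\sum_\xi\beta_\xi F_1(\xi^2-\Delta(y,z))\Bigr|\lesssim N^3H^{-1/2}.
$$
\end{lemma}

\begin{proof}
We group the pairs $(y,z)$ by the value $m$ of $\Delta$. By the Cauchy inequality
and Lemma~\ref{lem:energy}, the square of the sum is
$$
\lesssim N^2\sum_m\Bigl|\sum_\xi\beta_\xi F_1(\xi^2-m)\Bigr|^2
=N^2\int_0^1|\widehat F(4a\theta)|^2
\Bigl|\sum_\xi\beta_\xi\e(-\theta\xi^2)\Bigr|^2d\theta.
$$
By Lemmas~\ref{lem:energy} and~\ref{lem:corr}, the integral is
$\lesssim(N^6H^{-2})^{1/2}(N^2)^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:linear}
Suppose that $a\ne0$ or that $Q$ has no square terms. Then, uniformly in $\theta$,
$$
\sum_{y,z}\Bigl|\sum_x\e(\theta x)F(Q(x,y,z))\Bigr|\lesssim N^3H^{-1/3}.
$$
\end{lemma}

\begin{proof}
Let $a\ne0$. By~\eqref{eq:square}, for a large constant $C$ the inner sum equals
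$$
\int_0^1\e(-\lambda s)\sum_x\e((\theta-2a\lambda)x)
\sum_{|\xi|\le CN}\e(\lambda\xi)F_1(\xi^2-\Delta)\,d\lambda.
$$
The sum over $x$ does not depend on $(y,z)$, and its absolute value has integral
$O(\cL)$. So Lemma~\ref{lem:split} gives the result.

Now let $Q$ have no square terms. The pairs with $s=0$ contribute $O(N^2)$. For
$s\ne0$ put $G(s,m)=\sum_x\e(\theta x)F(sx+m)$. Shifting $x$, we get
$|G(s,t)|\le|G(s,t+js)|+2j$. We average this over $1\le j\le J$ and find that the
sum in question is
\begin{equation}\label{eq:shift}
\ll N^2J+\frac1J\sum_{0<|s|\ll N}\sum_m\kappa(s,m)|G(s,m)|,
\end{equation}
where $\kappa(s,m)$ counts the triples $(y,z,j)$ with $s(y,z)=s$ and
$t(y,z)+js=m$.

By~\eqref{eq:sv}, the sum $\sum\kappa(s,m)^2$ is at most $J$ times the number of
triples $(s,v,v')$ of size $O(N)$ with $s\mid b_3(v-v')(v+v')$. Treating
$v=\pm v'$ separately, we see that it is $\lesssim JN^2$. By Lemma~\ref{lem:corr},
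$$
\sum_{0<|s|\ll N}\sum_m|G(s,m)|^2\le N\sum_{0<|s|\ll N}\sum_{|h|<N}|c_F(sh)|
\ll N^4+N\sum_{m\ne0}\tau(m)|c_F(m)|\lesssim\frac{N^5}H.
$$
Thus~\eqref{eq:shift} is $\lesssim N^2J+N^{7/2}(JH)^{-1/2}$, and we take
$J=\lceil NH^{-1/3}\rceil$.
\end{proof}

\subsection{A model for the primes}

Put $\Lambda_W(n)=W/\varphi(W)$ if $\gcd(n,W)=1$, and $\Lambda_W(n)=0$ otherwise.
The following is the case of linear phases in a result of Tao and
Ter\"av\"ainen~\cite[Definition~2.1 and Theorem~2.7]{TaTe}.

\begin{lemma}\label{lem:model}
We have
$$
\max_\theta\Bigl|\sum_{1\le n\le M}(\Lambda(n)-\Lambda^\sharp(n))\e(\theta n)\Bigr|
\ll M\exp\bigl(-(\log M)^{1/11}\bigr),
$$
where either $\Lambda^\sharp=\Lambda_W$, or
$$
\Lambda^\sharp(n)=\Lambda_W(n)\bigl(1-n^{\beta-1}\chi(n)\bigr)
$$
for a real primitive character $\chi$ of conductor $r<w$ and a real zero $\beta$ of
its $L$-function with $0<1-\beta\ll1/\log w$.
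\end{lemma}

In the second case, Siegel's theorem gives
\begin{equation}\label{eq:Siegel}
r\gg\cL^B\qquad\text{for every }B>0.
\end{equation}
We now show that the term containing $\chi$ is negligible on product sets.

\begin{lemma}\label{lem:char}
Let $\chi$ be a real primitive character modulo $r$. For any weights of absolute
value at most $1$,
$$
\sum_{x,y,z\bmod r}\alpha_x\gamma_{y,z}\chi(Q(x,y,z))\ll r^{3-1/5}.
$$
\end{lemma}

\begin{proof}
By the Cauchy inequality, the square of the absolute value of the sum is at most
$r^2U$, where
$$
U=\sum_{x,x'\bmod r}\Bigl|\sum_{y,z\bmod r}\chi\bigl(Q(x,y,z)Q(x',y,z)\bigr)\Bigr|.
$$
The quantity $U$ factors over the prime powers exactly dividing $r$. The odd
part of $r$ is squarefree and $16\nmid r$.

Let $p$ be large in terms of $Q$, and suppose that $p\nmid xx'(x^2-x'^2)$. As
polynomials in $(y,z)$ modulo $p$, both $Q(x,y,z)$ and $Q(x',y,z)$ are absolutely
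irreducible, with the same nonzero quadratic part. They differ by
$(x-x')(a(x+x')+s(y,z))\ne0$, so they are not proportional. By the Lang--Weil
bound~\cite{LaWe}, the sum of the Legendre symbol of their product is
$O(p^{3/2})$. There are $O(p)$ other pairs $(x,x')$, so the factor of $U$ at $p$ is
$O(p^{7/2})$. The remaining factors are bounded, and hence $U\le r^{7/2+o(1)}$.
\end{proof}

\begin{lemma}\label{lem:main}
For a primitive form $Q$, arbitrary sets $\cX,\cY,\cZ$ and any $A>0$,
$$
\sum_{\cX\times\cY\times\cZ}\Lambda^\sharp(|Q|)
=\frac W{\varphi(W)}R_Q(\cX,\cY,\cZ)+O(N^3\cL^{-A}),
$$
where $\Lambda^\sharp(0)=0$.
\end{lemma}

\begin{proof}
We may assume that $\chi$ is present. We first show that for arbitrary sets and
every $B>0$,
\begin{equation}\label{eq:chiW}
\sum_{\substack{\cX\times\cY\times\cZ\\ \gcd(Q,W)=1}}\chi(Q)\ll N^3\cL^{-B}.
\end{equation}
Here $W$ can be replaced by $W_1=W/\gcd(W,r)$. Let $k=\lceil\cL^{1/2}\rceil$. By
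the Bonferroni inequalities,
$$
\Bigl|\mathbf 1_{\gcd(n,W_1)=1}-\sum_{\substack{d\mid\gcd(n,W_1)\\ \omega(d)<k}}\mu(d)\Bigr|
\le\sum_{\substack{d\mid\gcd(n,W_1)\\ \omega(d)=k}}1.
$$
Every $d$ which occurs is coprime to $r$ and satisfies $dr\le w^{k+1}\le N$. Since
$Q$ is primitive, it has at most $2^{\omega(d)}d^2$ zeros modulo $d$. We fix one
of them and group $x$, $y$ and $z$ by their residues modulo $r$. This produces
three weights of size $O(N/dr)$, so by Lemma~\ref{lem:char} the sum of $\chi(Q)$
over the triples congruent to this zero is $O(N^3d^{-3}r^{-1/5})$. The left side
of~\eqref{eq:chiW} is therefore
$$
\ll N^3r^{-1/5}\prod_{p<w}\Bigl(1+\frac2p\Bigr)
+\frac{N^3}{k!}\Bigl(\sum_{p<w}\frac2p\Bigr)^k,
$$
and~\eqref{eq:chiW} follows from~\eqref{eq:Siegel}.

Now cut $(0,N]^3$ into $K^3$ equal cubes, where $K=\lceil\cL^{4A+12}\rceil$. On
each of them $Q$ varies by $O(N^2/K)$. By Lemma~\ref{lem:energy}, the cubes on
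which $|Q|<N^2K^{-1/2}$ throughout contain $O(N^3K^{-1/4}\cL^{3/2})$ integer points.
On every other cube $Q$ has constant sign, and $|Q|^{\beta-1}$ is within
$O(K^{-1/2})$ of a constant in $[0,1]$. We apply~\eqref{eq:chiW} to the part of
$\cX\times\cY\times\cZ$ in each such cube, which is again a product set. This gives
$$
\sum_{\cX\times\cY\times\cZ}\bigl(\Lambda^\sharp-\Lambda_W\bigr)(|Q|)
\ll N^3\cL\bigl(K^3\cL^{-B}+K^{-1/4}\cL^{3/2}\bigr),
$$
which suffices when $B$ is large.
\end{proof}

\subsection{A sieve bound}

We call an integer \emph{sifted} if it has no prime factor in $(H,N^{1/20}]$.

\begin{lemma}\label{lem:sieve}
Suppose that $Q$ has no square terms and that $\|Q\|<H\le N^{1/40}$. Let $\cB$ be
the set of $(y,z)\in\cY\times\cZ$ for which $s(y,z)$ is sifted, and put
$V=(\log H)/\cL$. Then
\begin{align*}
\#\cB&\ll VYZ+N^2H^{-1/2}\cL^{O(1)},\\
\#\{(x,y,z)\in\cX\times\cB:Q(x,y,z)\text{ is sifted}\}
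&\ll V^2XYZ+N^3H^{-1/2}\cL^{O(1)}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\lambda_d$ be the Selberg sieve weights for the density $1/d$, supported on
the squarefree $d\le N^{1/20}$ whose prime factors all exceed $H$,
see~\cite[Chapter~6]{IwKo}. Write
$$
\nu(n)=\Bigl(\sum_{d\mid n}\lambda_d\Bigr)^2=\sum_{d\mid n}\nu_d.
$$
Then $\nu(n)=1$ for sifted $n$, and $|\nu_d|\le3^{\omega(d)}$. Moreover,
$$
V_0=\sum_d\frac{\nu_d}d\le\frac{20}{\cL}\prod_{p\le H}\Bigl(1-\frac1p\Bigr)^{-1}\ll V.
$$
Both claims follow by the Cauchy inequality from the bounds
\begin{equation}\label{eq:var}
\sum_z\Bigl|\sum_{y\in\cY}(\nu(s)-V_0)\Bigr|^2\lesssim\frac{N^3}H,\qquad
\sum_{y,z}\Bigl|\sum_{x\in\cX}(\nu(Q)-V_0)\Bigr|^2\lesssim\frac{N^4}H.
\end{equation}

We expand the square in the second sum. Since $\nu\le N^{1/10}$, the terms with
$x=x'$ contribute $O(N^{16/5})$. Fix $x\ne x'$, and $d,d'$ with
$\nu_d\nu_{d'}\neq0$. The proportion of pairs $(y,z)$ with $d\mid Q(x,y,z)$ and
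$d'\mid Q(x',y,z)$ is
$$
\prod_{p\mid dd'}\sigma_p+O(dd'/N),
$$
where the local densities satisfy $\sigma_p\le2/p$. Suppose that
$p\nmid xx'(x-x')$. If $p$ divides exactly one of $d,d'$, we count the points of a
hyperbola and get $\sigma_p=(p-1)/p^2$. If $p$ divides both, then $p$ divides $s$
and $t$, hence $y$ and $z$, and so $\sigma_p=p^{-2}$. In both cases $\sigma_p$ is
within $p^{-2}$ of the $p$-part of $1/dd'$. Therefore
\begin{align*}
\sum_{d,d'}|\nu_d\nu_{d'}|\Bigl|\prod_{p\mid dd'}\sigma_p-\frac1{dd'}\Bigr|
\ll\prod_{p\le N}\Bigl(1+\frac{30}p\Bigr)
\Bigl(\sum_{p>H}\frac1{p^2}+\sum_{\substack{p>H\\ p\mid xx'(x-x')}}\frac1p\Bigr)
\lesssim\frac1H.
\end{align*}
The errors $O(dd'/N)$ add up to $\lesssim N^{-3/5}$. So the mean of
$\nu(Q(x,y,z))\nu(Q(x',y,z))$ over $(y,z)$ differs from $V_0^2$ by $\lesssim1/H$.
Taking $d'=1$, we see that the mean of $\nu(Q(x,y,z))$ differs from $V_0$ by
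$\lesssim1/H$. This proves the second bound in~\eqref{eq:var}.

The first bound follows from the same computation with the conditions
$d\mid s(y,z)$ and $d'\mid s(y',z)$ on $z$. Now $\sigma_p\le1/p$ always, and for
$p\nmid y-y'$ the two cases give $\sigma_p=1/p$ and $\sigma_p=0$.
\end{proof}

\section{Proofs}

\subsection{A common reduction}\label{sec:red}

In the setting of Theorem~\ref{thm:sq} or~\ref{thm:nosq}, put
$$
\alpha(x)=\frac1{N^2}\sum_{y,z}\overline{\gamma_{y,z}F(Q(x,y,z))},\qquad
x\in\{1,\ldots,N\},
$$
and let $\alpha$ vanish at all other real numbers. By Lemma~\ref{lem:linear},
\begin{equation}\label{eq:alpha}
|\alpha|\le1,\qquad|\widehat\alpha|\le\delta N,\qquad\text{where }\delta\lesssim H^{-1/3}.
\end{equation}
We write $\vy=(y,z)$ and set
$$
T=\sum_{x,\vy}\alpha(x)\gamma_{\vy}F(Q(x,\vy))=N^2\sum_x|\alpha(x)|^2.
$$
The Cauchy inequality gives
\begin{equation}\label{eq:ST}
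S(F;\gamma)=N^2\sum_x|\alpha(x)|\le N^{3/2}T^{1/2}.
\end{equation}
It remains to bound $T$. From now on all cancellation comes
from~\eqref{eq:alpha}, and we use only the size and the support of $F$.

\subsection{Proof of Theorem~\ref{thm:sq}}

We may assume that $H$ is large. If the form $s$ vanishes identically, then
Lemma~\ref{lem:split} with $\beta_\xi=\alpha(\xi/2a)$ gives
$T\lesssim N^3H^{-1/2}$, which is enough. Otherwise we make a unimodular change of
variables $(y,z)\mapsto(u,v)$ so that, for a fixed integer $g\ge1$,
$$
s=gu,\qquad\Delta=c_0u^2+c_1uv+c_2v^2,\qquad u,v=O(N).
$$
Let $q$ be the product of the first $k$ primes, where $k$ is maximal subject to
$q\le H^{1/12}$. Then
\begin{equation}\label{eq:k}
k\gg\frac{\log H}{\log\log H},\qquad\delta q^4\lesssim1,
\end{equation}
with an absolute constant in the first bound. We put $D=N^4/q^2$.

\subsubsection*{The Cauchy inequality}
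We split $T$ according to the class of $\vy$ modulo $q$ and the value
$n=Q(x,\vy)$. By~\eqref{eq:square}, the integer $4an+\Delta(\vy)$ is a square
modulo $q$. There are $\ll2^{-k}\prod_{p\mid q}(p+1)\lesssim2^{-k}q$ squares modulo
$q$. So for each of the $q^2$ classes only $\lesssim2^{-k}N^2$ values of $n$ occur.
Hence
\begin{equation}\label{eq:TU}
T^2\lesssim2^{-k}q^2N^2U,\qquad
U=\sum_{\vy\equiv\vy'\bmod q}\bigl|\Phi_{u,u'}(\Delta(\vy)-\Delta(\vy'))\bigr|,
\end{equation}
where
$$
\Phi_{u,u'}(m)=\sum_{\substack{x,x'\\ \xi^2-\xi'^2=m}}\alpha(x)\overline{\alpha(x')},
\qquad\xi=2ax+gu,\quad\xi'=2ax'+gu'.
$$

Put $\eta=2c_2v+c_1u$ and $\eta'=2c_2v'+c_1u'$. We discard the pairs $(\vy,\vy')$
with $\Delta(\vy)=\Delta(\vy')$. There are $\lesssim N^2$ of them by
Lemma~\ref{lem:energy}, and $|\Phi_{u,u'}(0)|\le2N$. Among the rest we discard the
$O(N^3)$ pairs with $u=0$, $u=u'$ or $\eta=\pm\eta'$, using
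$|\Phi_{u,u'}(m)|\le2\tau(m)$. The discarded pairs contribute at most
$N^{3+o(1)}\ll D$ to $U$.

Let $\Psi_{u,u'}(m)$ be the number of remaining pairs with given $u,u'$ and with
$\Delta(\vy)-\Delta(\vy')=m$. Then
\begin{equation}\label{eq:UPsiPhi}
U\ll D+\Bigl(\sum_{u,u',m}\Psi_{u,u'}(m)^2\Bigr)^{1/2}
\Bigl(\sum_{u,u',m}|\Phi_{u,u'}(m)|^2\Bigr)^{1/2}.
\end{equation}
Here $u,u'=O(N)$ are congruent modulo $q$, and $m=O(N^2)$ is a nonzero multiple
of $q$. There are $O(N^2/q)$ pairs $(u,u')$ and $O(N^2/q)$ values of $m$.

\subsubsection*{The mean square of $\Psi$}
We claim that
\begin{equation}\label{eq:Psi}
\sum_{u,u',m}\Psi_{u,u'}(m)^2\lesssim D.
\end{equation}

Suppose that $c_2\ne0$. Then $4c_2\Delta=\eta^2-(c_1^2-4c_0c_2)u^2$, and
$\eta\equiv\eta'\pmod q$. Hence
$$
\frac{\eta-\eta'}q\,(\eta+\eta')=\frac{4c_2m+(c_1^2-4c_0c_2)(u^2-u'^2)}q.
$$
The right side is a nonzero integer $\ell=O(N^2/q)$, and
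$\Psi_{u,u'}(m)\le2\tau(\ell)$. For fixed $u,u'$, distinct $m$ give distinct
$\ell$. This proves~\eqref{eq:Psi}.

Suppose that $c_2=0$, so that $c_1\ne0$. Write $u'=u+qf$, where $uf\ne0$. The
values of $u,u',m$ determine $uv-u'v'$. Two solutions $(v,v')$ therefore differ
by a vector $(i+qj,i)$ with $u(i+qj)=u'i$, that is, with $uj=fi$. So $i$ is a
multiple of $u/\gcd(u,f)$ and determines $j$. This gives
$$
\Psi_{u,u'}(m)\ll N\gcd(u,f)/|u|.
$$
Since $\sum_m\Psi_{u,u'}(m)\ll N^2/q$, the left side of~\eqref{eq:Psi} is
$$
\ll\frac{N^3}q\sum_{0<|u|\ll N}\frac1{|u|}\sum_{0<|f|\ll N/q}\gcd(u,f)\lesssim D.
$$

\subsubsection*{The mean square of $\Phi$}
Let $C$ be a constant with $|\xi\pm\xi'|\le CN$ in the ranges above. Given a
solution of $\xi^2-\xi'^2=m$, put $d=\gcd(\xi-\xi',q)$. As $q$ is squarefree and
divides $m$, we have
$$
\xi-\xi'=di,\qquad\xi+\xi'=qj/d,\qquad ij=m/q,\qquad\gcd(i,q/d)=1,
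$$
with integers $i,j$. Conversely, these conditions force $d=\gcd(\xi-\xi',q)$. Thus
\begin{equation}\label{eq:Theta}
\Phi_{u,u'}(m)=\sum_{ij=m/q}\Theta_{u,u'}(i,j),\qquad
\Theta_{u,u'}(i,j)=\sum_d\alpha(x_d)\overline{\alpha(x'_d)},
\end{equation}
where $d$ runs over the positive divisors of $q$ with
\begin{equation}\label{eq:d}
\gcd(i,q/d)=1,\qquad|di|\le CN,\qquad|qj/d|\le CN,
\end{equation}
and where
$$
x_d=\frac{qj/d+di-2gu}{4a},\qquad x'_d=\frac{qj/d-di-2gu'}{4a}.
$$
The sum $\Theta$ has up to $2^k$ terms. We show that on average it has square
root cancellation:
\begin{equation}\label{eq:Theta2}
\sum_{u\equiv u'\bmod q}\ \sum_{i,j\ne0}|\Theta_{u,u'}(i,j)|^2\lesssim2^kD.
\end{equation}
Here $u$ and $u'$ may run over all integers. Note that~\eqref{eq:d} does not
involve them.

We open the square, obtaining two divisors $d$ and $d'$. Let $d=d'$.
By~\eqref{eq:d} there are $O(N^2/q)$ pairs $(i,j)$. The support of $\alpha$ confines
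$u$ and $u'$ to intervals of length $O(N)$, so there are $O(N^2/q)$ pairs $(u,u')$.
These terms contribute $O(2^kD)$ in total.

Now fix $d\ne d'$, and then $u'$ and $j$, for which there are $O(N^2)$ choices.
For each $i$, the only factor which depends on $u$ is
$\alpha(x_{d'}+h)\overline{\alpha(x_{d'})}$, where
$$
h=\frac{(d-d')i+(q/d-q/d')j}{4a}.
$$
This factor vanishes unless $h$ and $x_{d'}$ are integers. As $u$ runs over its
class modulo $q$, the integer values of $x_{d'}$, if there are any, run over one
full class modulo $r_0=gq/\gcd(gq,2a)$. Distinct $i$ give distinct $h$. Hence the
sum over $i$ and $u$ is at most
$$
\sum_h\sum_{b\bmod r_0}\Bigl|\sum_{x\equiv b\bmod r_0}\alpha(x+h)\overline{\alpha(x)}\Bigr|
\ll q^{1/2}\delta N^2
$$
in absolute value, by Lemma~\ref{lem:corr}. So the terms with $d\ne d'$ contribute
$$
\ll4^kq^{1/2}\delta N^4\le2^kD\,\delta q^4\lesssim2^kD,
$$
by~\eqref{eq:k}. This proves~\eqref{eq:Theta2}.

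From~\eqref{eq:Theta} and the bound $|\Theta|\le2^k$ we get
$$
|\Phi_{u,u'}(m)|^2\le2\tau(m/q)\sum_{ij=m/q}|\Theta_{u,u'}(i,j)|^2
\le2^{k+1}\sum_{ij=m/q}\tau(ij)|\Theta_{u,u'}(i,j)|.
$$
We sum this over the ranges of~\eqref{eq:UPsiPhi}, where
$\sum_{u,u',i,j}\tau(ij)^2\lesssim D$. The Cauchy inequality
and~\eqref{eq:Theta2} yield
\begin{equation}\label{eq:Phi}
\sum_{u,u',m}|\Phi_{u,u'}(m)|^2\lesssim2^{3k/2}D.
\end{equation}

\subsubsection*{Conclusion}
Inserting~\eqref{eq:Psi} and~\eqref{eq:Phi} in~\eqref{eq:UPsiPhi}, we find that
$U\lesssim2^{3k/4}D$. Then $T^2\lesssim2^{-k/4}N^6$ by~\eqref{eq:TU}, and
$S(F;\gamma)\lesssim2^{-k/16}N^3$ by~\eqref{eq:ST}. The theorem follows
from~\eqref{eq:k}.\qed

\subsection{Proof of Theorem~\ref{thm:nosq}}

We write $T=\sum_qT_q$, where $q$ runs over the primes in $(H,N^{1/2}]$ and $T_q$
collects the pairs $\vy$ for which $q$ is the least prime factor of $s(\vy)$ in this
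interval. The Cauchy inequality in the variable $n=Q(x,\vy)$ gives
\begin{equation}\label{eq:Tq}
|T_q|^2\ll N^2U_q,\qquad U_q=\sum_{\vy,\vy'}|\Phi_{s,s'}(t'-t)|.
\end{equation}
Here $s=s(\vy)$ and $s'=s(\vy')$ are nonzero multiples of $q$, we write
$t=t(\vy)$ and $t'=t(\vy')$, and
$$
\Phi_{s,s'}(m)=\sum_{sx-s'x'=m}\alpha(x)\overline{\alpha(x')}.
$$
We put $s=qu$ and $s'=qu'$, so that $0<|u|,|u'|\ll N/q$. Only multiples $m=t'-t$
of $q$ contribute to $U_q$. For these, \eqref{eq:sv} gives
\begin{equation}\label{eq:vv}
b_3(v^2-v'^2)=4b_1b_2m+b_3(s^2-s'^2)=q\ell
\end{equation}
with an integer $\ell=O(N^2/q)$.

For the pairs with $v=\pm v'$ we use the trivial bound
$\Phi_{s,s'}(m)\ll N\gcd(u,u')/|u'|$. They contribute
$$
\ll N^2\sum_{u,u'}\frac{\gcd(u,u')}{|u'|}\lesssim\frac{N^3}q\le\frac{N^4}{q^{5/2}}
$$
to $U_q$. Let $\Psi_{s,s'}(m)$ be the number of other pairs with given $s,s'$ and
with $t'-t=m$. By~\eqref{eq:vv} we have
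$\Psi_{s,s'}(m)\le2\tau(q\ell)\le4\tau(\ell)$, and therefore
\begin{equation}\label{eq:Psi2}
\sum_{u,u'}\ \sum_{m\equiv0\bmod q}\Psi_{s,s'}(m)^2\lesssim N^4q^{-3}.
\end{equation}

On the other hand,
$$
\sum_m|\Phi_{s,s'}(m)|^2=\sum_{uh=u'h'}c_\alpha(h)\overline{c_\alpha(h')}.
$$
We sum this over $u,u'$. The terms with $h=h'=0$ give $O(N^4q^{-2})$. In the other
terms we use $|c_\alpha(h')|\le N$, and note that $u$ and $h$ leave at most
$2\tau(u)\tau(h)$ choices for $(u',h')$. By Lemma~\ref{lem:corr},
\begin{equation}\label{eq:Phi2}
\sum_{u,u'}\sum_m|\Phi_{s,s'}(m)|^2
\ll\frac{N^4}{q^2}+N\sum_u\tau(u)\sum_{h\ne0}\tau(h)|c_\alpha(h)|
\lesssim\frac{N^4}q\Bigl(\frac1q+\delta\Bigr).
\end{equation}
Combining~\eqref{eq:Psi2} and~\eqref{eq:Phi2}, we obtain
$$
U_q\lesssim N^4q^{-2}(q^{-1}+\delta)^{1/2}\lesssim N^4q^{-2}H^{-1/6}.
$$
By~\eqref{eq:Tq} we have $T_q\lesssim N^3q^{-1}H^{-1/12}$, and so
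$T\lesssim N^3H^{-1/12}$. The theorem follows from~\eqref{eq:ST}.\qed

\subsection{Proof of Theorem~\ref{thm:sets}}

Let $H=\exp(\cL^{1/12})$. We put
$$
F(n)=\frac{\Lambda(|n|)-\Lambda^\sharp(|n|)}{3\cL}\qquad\text{for }|n|\le M,
$$
and $F(n)=0$ otherwise. Since $\Lambda^\sharp\ll\cL^{1/10}$, Lemma~\ref{lem:model}
shows that $F$ is $H$-uniform for large $N$. By Lemma~\ref{lem:main}, it remains to
estimate
$$
E=\sum_{\cX\times\cY\times\cZ}\bigl(\Lambda(|Q|)-\Lambda^\sharp(|Q|)\bigr).
$$

If $Q$ has a square term, we permute the variables so that $a\ne0$. Then
Theorem~\ref{thm:sq}, with $\gamma$ the indicator function of $\cY\times\cZ$, gives
$E\ll N^3\cL^{-A}$.

Suppose that $Q$ has no square terms. By Theorem~\ref{thm:nosq}, the pairs $(y,z)$
for which $s$ is nonzero and has a prime factor in $(H,N^{1/2}]$ contribute
$O(N^3\cL^{-A})$ to $E$. The pairs with $s=0$ contribute $O(N^2\cL)$. All other
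pairs lie in the set $\cB$ of Lemma~\ref{lem:sieve}, where now $V=\cL^{-11/12}$.
That lemma gives
$$
\sum_{\cX\times\cB}|\Lambda^\sharp(|Q|)|\ll\cL^{1/10}VXYZ+N^3\cL^{-A}.
$$
If $\Lambda(|Q|)\ne0$, then either $Q$ is sifted or $|Q|$ is a power of a prime
$p\le N^{1/20}$. By Lemma~\ref{lem:energy}, the latter happens for $\lesssim N^{5/2}$
triples. Using Lemma~\ref{lem:sieve} again, we get
$$
\sum_{\cX\times\cB}\Lambda(|Q|)\ll\cL V^2XYZ+N^3\cL^{-A}.
$$
Both $\cL^{1/10}V$ and $\cL V^2$ are at most $\cL^{-4/5}$, which completes the
proof.\qed

\subsection{Proof of Theorem~\ref{thm:primes}}

We take $\cX=\cY=\cZ$ to be the set of primes up to $N$, and denote by $P$ and $R$
the two quantities in Theorem~\ref{thm:sets}. Modulo a large prime $p$ the form $Q$
has $p^2$ zeros, and $O(p)$ of them have a zero coordinate. Hence
\begin{equation}\label{eq:rho}
\frac{\rho(p)}{(p-1)^3}=\frac1p+O\Bigl(\frac1{p^2}\Bigr).
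\end{equation}
For every $p$ we have $\rho(p)\le2p^2\le8(p-1)^2$.

Let $d\mid W$ and $d\le N^{1/3}$. Sorting the primes into classes modulo $d$, we see
that the number of triples with $d\mid Q(p_1,p_2,p_3)$ is
$$
\frac{\rho(d)}{\varphi(d)^3}\pi(N)^3+O\Bigl(8^{\omega(d)}N^2
\Bigl(1+\max_{\gcd(b,d)=1}\Bigl|\pi(N;d,b)-\frac{\pi(N)}{\varphi(d)}\Bigr|\Bigr)\Bigr).
$$
By the Cauchy inequality and the Bombieri--Vinogradov
theorem~\cite[Theorem~17.1]{IwKo}, the sum of these error terms over $d$ is
$O(N^3\cL^{-10})$.

If $\rho(p)=(p-1)^3$ for some $p$, then $\fS(Q)=0$, and $R=O(N^2)$ because one of the
$p_i$ must equal $p$. Otherwise the fundamental lemma of the
sieve~\cite[Lemma~6.3]{IwKo} gives
$$
R=\pi(N)^3\prod_{p<w}\Bigl(1-\frac{\rho(p)}{(p-1)^3}\Bigr)+O(N^3\cL^{-10}).
$$
In both cases, Theorem~\ref{thm:sets} and~\eqref{eq:rho} show that
$$
P=\bigl(\fS(Q)+O(\cL^{-4/5})\bigr)N^3\cL^{-3}.
$$
By Lemma~\ref{lem:energy}, there are $O(N^3\cL^{-8})$ triples for which $|Q|$ is a
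proper prime power or is at most $N^2\cL^{-20}$. Every other triple which
contributes to $P$ gives a prime value and has weight $2\cL+O(\log\cL)$. The result
follows.\qed

\section{Comments and further applications}

Theorems~\ref{thm:sq} and~\ref{thm:nosq} are not specific to the primes. For
example, by Davenport's bound~\cite[Theorem~13.10]{IwKo}, the restriction of
$\mu(|n|)$ to $0<|n|\le M$ is $\cL^B$-uniform for each fixed $B$ and large $N$.
Applying Theorem~\ref{thm:nosq} and the first bound of Lemma~\ref{lem:sieve} with
$H=\cL^B$, we obtain
$$
\sum_{x\in\cX}\sum_{y\in\cY}\sum_{z\in\cZ}\mu(xy+xz+yz)
\ll XYZ\,\frac{\log\log N}{\log N}+\frac{N^3}{(\log N)^A}
$$
for arbitrary sets $\cX,\cY,\cZ\subseteq\{1,\ldots,N\}$.

The term $N^3\cL^{-A}$ in Theorem~\ref{thm:sets} is dictated by~\eqref{eq:Siegel},
which also makes the implied constant ineffective. The term $XYZ\cL^{-4/5}$ comes
from the pairs $(y,z)$ excluded in Theorem~\ref{thm:nosq}. We do not know whether
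the restriction on the support of $\gamma$ in that theorem can be removed.

\end{document}
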